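\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sw}{\mathcal S}
\newcommand{\In}{\mathcal I}
\newcommand{\TT}{\mathcal T}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Inverse scattering for NLS]{The nonlinear Schr\"odinger scattering map determines a time-dependent metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse scattering problem for the equation
$$
(D_t+\Delta_{g(t),A(t)}+V)u=\beta|u|^{p-1}u\quad\text{on }\RR^{n+1},\qquad n\ge2,\quad p\ge3\text{ odd},
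$$
whose coefficients are smooth and agree with those of the flat equation outside a compact subset of spacetime. If $\beta$ has no zeros, the small data scattering map determines the metric $g$, the potentials $A$ and $V$, and the coefficient $\beta$, up to a time-dependent change of spatial coordinates and a change of phase. No geometric condition is imposed: the metrics may have conjugate points and trapped geodesics, and need not be analytic in any variable. The proof uses module regularity with differential generators, in the sense of Gell-Redman, Gomes and Hassell, at infinite time, and wave packets along a single fast trajectory. It shows that the operator comparing the solutions of two such equations at a fixed time is a weighted composition operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the inverse scattering problem for the nonlinear Schr\"odinger equation
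\begin{equation}\label{eq:nls}
Pu:=(D_t+\Delta_{g,A}+V)u=\beta|u|^{p-1}u
\end{equation}
on $\RR_t\times\RR^n_z$. Throughout, $n\ge2$ and $p\ge3$ is an odd integer. We write $D=-i\partial$, $\Delta=\sum_jD_{z_j}^2$, and
$$
\Delta_{g,A}=|g|^{-1/2}(D_{z_j}-A_j)\,|g|^{1/2}g^{jk}\,(D_{z_k}-A_k).
$$
Here $g(t)$ is a Riemannian metric and $A(t)$ a real one-form on $\RR^n$, while $V$ and $\beta$ are complex valued. We call $P$ \emph{admissible} if $g,A,V$ are smooth in $(t,z)$ and, outside a compact subset of spacetime, $g$ is Euclidean, $A=0$ and $V=0$. We call the equation admissible if in addition $\beta$ is smooth, has no zeros, and equals a constant $\beta_0$ outside a compact set. The numbers $p$ and $\beta_0$ are fixed. We choose $T,R>1$ so that all these compact sets lie in $\{|t|\le T-1,\ |z|\le R-1\}$.

Small solutions of \eqref{eq:nls} are asymptotically free:
\begin{equation}\label{eq:asymp}
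e^{it\Delta}u(t)\to f\quad(t\to-\infty),\qquad e^{it\Delta}u(t)\to S(f)\quad(t\to+\infty).
\end{equation}
The inverse problem is to recover the equation, and above all the metric, from the scattering map $S$.

\subsection{Previous results from \cite{GGH}}
For nontrapping $g(t)$, $A=0$ and constant $\beta$, Gell-Redman, Gomes and Hassell \cite{GGH} construct the map $S$ (conjugated by the Fourier transform) and show that it preserves a scale of spaces measuring regularity and decay together. They build on the linear theory of \cite{GGH0} and on the notion of module regularity from \cite{HMV}.

Their key step is to measure regularity by a module whose generators are \emph{differential} operators adapted to the free flow, among them the translations and the Galilean boosts. Once an explicit oscillatory factor is removed, these generators become ordinary derivatives and weights. Products can then be estimated by the Leibniz rule, with the sharp decay in time. The inverse problem is not considered in \cite{GGH}.

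\subsection{New results}
We use this idea at infinite time, where it produces $S$ and its leading nonlinear term with no nontrapping assumption. Let
$$
\Sigma^k=\{f: z^\alpha D_z^{\alpha'}f\in L^2(\RR^n)\text{ for }|\alpha|+|\alpha'|\le k\},
$$
and let $\Sw$ be the Schwartz space. Write $U(t)f$ for the solution of $Pu=0$ that equals $e^{-it\Delta}f$ for $t\le-T$. The linear scattering map $S_0$ is defined by $U(t)=e^{-it\Delta}S_0$ for $t\ge T$.

\begin{proposition}\label{prop:forward}
Let \eqref{eq:nls} be admissible and let $k>n/2$ be an integer. For each sufficiently small $f\in\Sigma^k$ there is a unique solution $u\in C(\RR;\Sigma^k)$ satisfying the first condition in \eqref{eq:asymp} in $\Sigma^k$. The second limit exists in $\Sigma^k$. For fixed $f\in\Sigma^k$, as $\epsilon\to0^+$,
\begin{equation}\label{eq:born}
\begin{gathered}
S(\epsilon f)=\epsilon S_0f+i\epsilon^pS_0B(f)+O(\epsilon^{2p-1}),\\
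B(f)=\int_\RR U(t)^{-1}\big(\beta|U(t)f|^{p-1}U(t)f\big)\,dt .
\end{gathered}
\end{equation}
\end{proposition}

Some changes of the equation cannot be detected by $S$.

\begin{defn}
A \emph{gauge transformation} is a map $Gu=m\cdot(u\circ\Psi)$, where $\Psi(t,z)=(t,\psi_t(z))$ is a diffeomorphism of $\RR^{n+1}$, $m$ is smooth with $|m|=1$, and $\Psi=\mathrm{Id}$, $m=1$ outside a compact set. Two admissible equations are \emph{gauge equivalent} if, for some such $G$,
$$
P_2G=GP_1,\qquad \beta_2=\beta_1\circ\Psi .
$$
\end{defn}

For the inverse problem we use wave packets along one trajectory of speed $2/h$, with similar generators, recentred and rescaled. Here is the outline. Suppose that two equations have the same scattering map, fix a time $t_0$, and put
\begin{equation}\label{eq:W}
W=W(t_0)=U_2(t_0)U_1(t_0)^{-1}.
\end{equation}
We linearize $B$ at a fixed solution and test against a fast wave packet that arrives at time $t_0$. In the limit $h\to0$ we obtain
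\begin{equation}\label{eq:rayintro}
\int_{\gamma_1}\beta_1|v|^{p-1}\,ds=\int_{\gamma_2}\beta_2|Wv|^{p-1}\,ds\qquad\text{for all }v\in\Sw .
\end{equation}
Here $\gamma_j$ is a geodesic of $g_j(t_0)$, both geodesics come in along the same line, and both escape again.

We do not invert any ray transform. Since $v$ is arbitrary, \eqref{eq:rayintro} shows that if $v$ vanishes on $\gamma_1$, then $Wv$ vanishes on $\gamma_2$. Applying this to several geodesics through one point, we find that the value of $Wv$ there depends on the value of $v$ at a single point. Thus $W(t)$ is itself the desired gauge transformation. Trapping does no harm, because escaping geodesics pass through a dense set of points for every metric. This leads to the main theorem.

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $p\ge3$ be odd, and let $k>n/2$ be an integer. For two admissible equations with scattering maps $S_1,S_2$, the following are equivalent.
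\begin{enumerate}
\item[(i)] The equations are gauge equivalent.
\item[(ii)] $S_1=S_2$ on a neighbourhood of $0$ in $\Sigma^k$.
\item[(iii)] $\|S_1(\epsilon f)-S_2(\epsilon f)\|_{L^2}=o(\epsilon^p)$ as $\epsilon\to0^+$, for every $f\in\Sw$.
\end{enumerate}
In this case $g_2(t)=\psi_t^*g_1(t)$ for every $t$.
\end{theorem}

\begin{cor}\label{cor:main}
Suppose that $S_1=S_2$ near $0$ and that $g_1=g_2$. Then $\beta_1=\beta_2$, and there is a real $\theta\in C_c^\infty(\RR^{n+1})$ with
$$
A_2=A_1+d_z\theta,\qquad V_2=V_1-\partial_t\theta .
$$
\end{cor}

Theorem~\ref{thm:main} applies in particular to the cubic equation in every dimension $n\ge2$, for all the metrics and potentials allowed in \cite{GGH}. Polynomial nonlinearities are treated in Theorem~\ref{thm:poly}.

\begin{remark}
The nonlinearity is essential to the proof. We make no claim that $S_0$ alone determines a general time-dependent metric. The proof also uses $n\ge2$, in order to have many geodesics through a point.
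\end{remark}

\subsection{Relation to existing literature}
The closest results concern the linear map $S_0$. For nontrapping metrics, Hassell and Jia \cite{HJ} describe it as a Fourier integral operator associated with the classical scattering relation. This leads to the determination of $g(t)$ under a convexity hypothesis \cite{Jia}, through the lens rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV}. That route cannot reach all metrics, since lens rigidity can fail in the presence of trapping \cite{CK}. For coefficients independent of time, the boundary control method recovers a general metric from boundary data \cite{KKLM}, but it does not apply to general smooth time dependence. For the flat metric, time-dependent potentials are recovered from the initial-to-final map in \cite{CR}.

Inverse scattering for nonlinear Schr\"odinger equations by a small amplitude expansion goes back to Strauss \cite{Strauss} and Weder \cite{Weder}. Recent results include \cite{KMV,CKMV,MZ}. These works recover potentials or nonlinearities on Euclidean space. Lassas, Oksanen, Sahoo, Salo and Tetlow \cite{LOSST} recover lower order and nonlinear coefficients on a known manifold, under geometric hypotheses. Kurylev, Lassas and Uhlmann \cite{KLU} discovered, for wave equations, that a nonlinearity can reveal a time-dependent geometry when the linear problem is open. To our knowledge, Theorem~\ref{thm:main} is the first result for a Schr\"odinger equation that determines a general smooth time-dependent metric with no geometric hypothesis.

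Several of our tools are classical. The product estimate in Section~\ref{sec:alg} is the usual one for the Galilean operator, arranged as in \cite{GGH}. High velocity limits in inverse scattering are due to Enss and Weder \cite{EW}. The expansion in the appendix is the wave packet method of Hagedorn \cite{Hag} and Combescure and Robert \cite{CRo}. The representation of disjointness preserving operators as weighted compositions is familiar from, for example, \cite{Jarosz}. What is new here is the use of \eqref{eq:rayintro} as a statement about the operator $W$, and the deduction that $W$ is local.

\subsection{Structure of this article}
Section~\ref{sec:lin} collects the facts we need about linear propagators and geodesics. Section~\ref{sec:mod} treats module regularity and products at infinite time, and wave packets along a bicharacteristic, and proves Proposition~\ref{prop:forward}. Section~\ref{sec:inv} proves the main theorem. The propagation of wave packets along a bicharacteristic is proved in the appendix.

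\section{Propagators and bicharacteristics}\label{sec:lin}

\subsection{The linear equation}

\begin{lemma}\label{lem:prop}
Let $P$ be admissible and let $k\ge0$ be an integer. The propagator of $Pu=0$ between any two times in $[-T,T]$ is bounded on $H^k$ and on $\Sigma^k$, uniformly in these times. Each $U(t)$ is an automorphism of $\Sw$, and $U(\cdot)f\in C^\infty(\RR;\Sw)$ for $f\in\Sw$.
\end{lemma}

\begin{proof}
The operator $H(t)=1+\Delta_{g,A}$ is uniformly elliptic and self-adjoint on $L^2(dg(t))$. For $l\ge0$, the operators $\partial_t(H^l)$ and $[H^l,V]$ have order at most $2l$. Hence
$$
\frac{d}{dt}\|H^lu\|_{L^2(dg(t))}^2=O\big(\|u\|_{H^{2l}}^2\big).
$$
Elliptic regularity and Gronwall's inequality give the $H^{2l}$ bound in both time directions, and interpolation gives the $H^k$ bound. Existence follows from these estimates in the standard way.

For the weights, we have $P(z^\alpha u)=[P,z^\alpha]u$ and
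$$
\|[P,z^\alpha]u\|_{H^{k-|\alpha|}}\lesssim\sum_{|\alpha'|<|\alpha|}\|z^{\alpha'}u\|_{H^{k-|\alpha'|}}.
$$
Induction on $|\alpha|$, with truncated weights to justify the computation, gives the $\Sigma^k$ bound. Time derivatives are estimated from the equation.
\end{proof}

The evolution need not be unitary, so we introduce the admissible operator
$$
P^\dagger=D_t+\Delta_{g,A}+\overline V+D_t\log|g|^{1/2}
$$
and its solution operator $U^\dagger(t)$. Differentiating in $t$ shows that
\begin{equation}\label{eq:pairing}
\int U(t)f\ \overline{U^\dagger(t)f'}\,dg(t)=\int f\,\overline{f'}\,dz\qquad\text{for all }t .
\end{equation}

\subsection{Incoming and escaping bicharacteristics}\label{sec:geo}
Fix $t_0\in(-T,T)$ and put $\sigma(z,\zeta)=g^{jk}(t_0,z)\zeta_j\zeta_k$. A \emph{bicharacteristic} is a solution $c(\tau)=(x(\tau),\xi(\tau))$ of
$$
\dot x=\partial_\zeta\sigma,\qquad\dot\xi=-\partial_z\sigma,\qquad\sigma=1 .
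$$
Thus $x(\tau)$ is a geodesic of speed $2$. We call $c$ \emph{incoming} if $|x(\tau)|\to\infty$ as $\tau\to-\infty$, and \emph{escaping} if this also holds as $\tau\to+\infty$. Let $\In\subset\{\sigma=1\}$ be the set of initial values $c(0)$ of incoming bicharacteristics, and let $\In(x)$ be its fibre over $x\in\RR^n$.

Let $\Lambda\cong\RR^n\times S^{n-1}$ be the space of parametrized lines $\lambda(\tau)=(x_0+2\tau\xi_0,\xi_0)$ with $|\xi_0|=1$. Each $\lambda$ agrees for $\tau\ll0$ with exactly one bicharacteristic $c$. The map $\lambda\mapsto c(0)$ is a diffeomorphism $\omega:\Lambda\to\In$ that intertwines the two flows.

\begin{lemma}\label{lem:geo}
The set $\In$ is open, and $\In(x)\ne\emptyset$ for every $x$. The initial values of escaping bicharacteristics form an open dense subset of $\In$.
\end{lemma}

\begin{proof}
Geodesics are straight in $\{|z|\ge R\}$. Hence a geodesic tends to infinity as $\tau\to+\infty$ if and only if at some time $|x|>R$ and $\frac{d}{d\tau}|x|>0$. Otherwise it eventually stays in $\{|z|\le R\}$. This criterion and its time reversal prove both openness statements.

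By the Hopf--Rinow theorem, $x$ can be joined by a geodesic to a point of norm greater than $\max(|x|,R)$. This geodesic satisfies the criterion. Reversing it gives an element of $\In(x)$.

Let $\Phi_\tau$ be the flow on $\{\sigma=1\}$, and let $K$ be the compact set of points whose forward orbit stays over $\{|z|\le R\}$. Then $\Phi_1(K)\subset K$, and $\Phi_1$ preserves Liouville measure. So almost every point of $K$ lies in $\bigcap_{l\ge0}\Phi_l(K)$, and such a point is not in $\In$. Therefore $K\cap\In$ is a null set. The non-escaping part of $\In$ equals $\bigcup_{l\ge0}\Phi_{-l}(K\cap\In)$. It is also null, so its complement is dense.
\end{proof}

\section{Module regularity and products}\label{sec:mod}

\subsection{The Galilean module and the scattering map}\label{sec:alg}
For $|t|\ge T$ we use the generators $D_z$ and $J=z-2tD_z=e^{-it\Delta}ze^{it\Delta}$. To remove the oscillation, set
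$$
u^\flat(y)=|2t|^{n/2}e^{-it|y|^2}u(2ty).
$$
This map is unitary on $L^2$ and $(Ju)^\flat=-D_yu^\flat$. Consequently
\begin{equation}\label{eq:flat}
\|e^{it\Delta}u\|_{\Sigma^k}\simeq\|u\|_{H^k}+\|u^\flat\|_{H^k}.
\end{equation}

\begin{lemma}\label{lem:alg}
Let $k>n/2$ and $u_l=U(t)f_l$ for $1\le l\le p$. Then
$$
\big\|U(t)^{-1}(\beta\,u_1\overline{u_2}u_3\cdots\overline{u_{p-1}}u_p)\big\|_{\Sigma^k}\lesssim\ang t^{-n(p-1)/2}\prod_{l=1}^p\|f_l\|_{\Sigma^k}.
$$
\end{lemma}

\begin{proof}
For $|t|\le T$, use Lemma~\ref{lem:prop} and the fact that $\Sigma^k$ is an algebra. For $|t|\ge T$, $\beta$ is constant and $U(t)$ is $e^{-it\Delta}$ or $e^{-it\Delta}S_0$, with $S_0$ an automorphism of $\Sigma^k$. Phase invariance gives
$$
(u_1\overline{u_2}\cdots u_p)^\flat=|2t|^{-n(p-1)/2}\,u_1^\flat\overline{u_2^\flat}\cdots u_p^\flat .
$$
Since $H^k$ is an algebra, this bounds the second term in \eqref{eq:flat} for the product. For the first term, use the tame product estimate in $H^k$ together with $\|u_l\|_{L^\infty}\lesssim|t|^{-n/2}\|u_l^\flat\|_{H^k}$.
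\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forward}]
In terms of $a(t)=U(t)^{-1}u(t)$, the problem is
\begin{equation}\label{eq:inteq}
a(t)=f+i\int_{-\infty}^tU(s)^{-1}\big(\beta|U(s)a(s)|^{p-1}U(s)a(s)\big)\,ds .
\end{equation}
The weight in Lemma~\ref{lem:alg} is integrable, since $n(p-1)/2\ge2$. For small $f$, the right side of \eqref{eq:inteq} is therefore a contraction on a small ball of $C_b(\RR;\Sigma^k)$. Gronwall's inequality gives uniqueness without a size restriction. The limit $a(+\infty)$ exists, and $S(f)=S_0a(+\infty)$. Finally, $a-f=O(\|f\|_{\Sigma^k}^p)$, and substituting this in \eqref{eq:inteq} gives \eqref{eq:born}.
\end{proof}

\subsection{The module of a bicharacteristic}
Fix $t_0\in(-T,T)$ and a bicharacteristic $c=(x,\xi)$. For small $h>0$ we always write
$$
t=t_0+h\tau .
$$
We now take as generators the differential operators
$$
h^{-1/2}\big(z-x(\tau)\big),\qquad h^{-1/2}\big(hD_z-\xi(\tau)\big).
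$$
The unitary map
$$
\TT_c(\tau)\varphi(z)=h^{-n/4}\,e^{i(\tau+\xi(\tau)\cdot(z-x(\tau)))/h}\,\varphi(Z),\qquad Z=h^{-1/2}(z-x(\tau)),
$$
accounts for the oscillation, and conjugates these generators to $Z$ and $D_Z$. A family $\varphi_h(\tau)$ is called \emph{regular} if, uniformly in $h$ and $\tau$,
\begin{equation}\label{eq:regular}
\|Z^\alpha D_Z^{\alpha'}\varphi_h(\tau)\|_{L^2}\le C_{\alpha,\alpha'}\ang\tau^{|\alpha|}\qquad\text{for all }\alpha,\alpha' .
\end{equation}
A \emph{packet on the line} $\lambda\in\Lambda$ is a family $f_h\in\Sw$ such that
\begin{equation}\label{eq:packet}
e^{-it\Delta}f_h=\TT_\lambda(\tau)e^{-i\tau\Delta}\chi_h,\qquad\chi_h\text{ bounded in }\Sw .
\end{equation}
The right side is a free solution for any $\chi_h$; see \eqref{eq:freeconj}. The notion of a packet does not depend on $P$.

\begin{proposition}\label{prop:packet}
Let $P$ be admissible, and let $c$ be the bicharacteristic that comes in along $\lambda$. Let $I=\RR$ if $c$ is escaping, and $I=(-\infty,0]$ otherwise. Fix $k,N\in\mathbb N$.
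\begin{enumerate}
\item[(a)] For every packet $f_h$ on $\lambda$ there is a regular family $\varphi_h(\tau)$, $\tau\in I$, such that
$$
\|U(t)f_h-\TT_c(\tau)\varphi_h(\tau)\|_{H^k}\lesssim h^N\qquad\text{for }\tau\in I,\ |t|\le T .
$$
\item[(b)] For every $\varphi\in\Sw$ there is a packet $f_h$ on $\lambda$ such that
$$
\|U(t_0)f_h-\TT_c(0)\varphi\|_{H^k}\lesssim h^N .
$$
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app}. Note that (a) covers a range of $\tau$ of length comparable to $1/h$.

\subsection{Products of packets}
The product of a packet with the conjugate of the corresponding adjoint packet concentrates on a geodesic at a single time.

\begin{proposition}\label{prop:limit}
Let $c$ be escaping, and let $f_h$ be a packet on its incoming line with $\|f_h\|_{L^2}=1$. Put $u=U(t)f_h$ and $u^\dagger=U^\dagger(t)f_h$. For every $q\in C([-T,T];\Sw)$,
$$
\lim_{h\to0}\frac1h\int_{-T}^T\!\int q\,u\,\overline{u^\dagger}\,dg(t)\,dt=\int_\RR q(t_0,x(\tau))\,d\tau .
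$$
\end{proposition}

\begin{proof}
Let $F_h(\tau)$ be the inner integral at $t=t_0+h\tau$. We apply Proposition~\ref{prop:packet}(a) with $k=0$ and $N=2$. By \eqref{eq:pairing}, $\int u\overline{u^\dagger}\,dg(t)=1$, and by Lemma~\ref{lem:prop}, $\|u^\dagger\|_{L^2}\lesssim1$. Hence
$$
|F_h(\tau)-q(t,x(\tau))|\lesssim\big\|\big(q(t,\cdot)-q(t,x(\tau))\big)u\big\|_{L^2}\lesssim h^{1/2}\ang\tau+h^2 .
$$
So $F_h(\tau)\to q(t_0,x(\tau))$ for each $\tau$.

Next, $|F_h(\tau)|\lesssim\|\ang z^{-2}u\|_{L^2}$. For large $|\tau|$ we have $|x(\tau)|\ge|\tau|$. On $\{|z|\ge|\tau|/2\}$ the weight $\ang z^{-2}$ is $O(\ang\tau^{-2})$. On $\{|z|\le|\tau|/2\}$ we have $|Z|\ge|\tau|/(2h^{1/2})$, so \eqref{eq:regular} with $|\alpha|=4$ shows that the $L^2$ norm of $u$ there is $O(h^2)$. Since $|\tau|\le2T/h$, it follows that $|F_h(\tau)|\lesssim\ang\tau^{-2}$. Dominated convergence finishes the proof.
\end{proof}

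\section{Determination of the equation}\label{sec:inv}

In Sections~\ref{sec:ray} and \ref{sec:local} we assume condition (iii) of Theorem~\ref{thm:main}. By \eqref{eq:born}, the two equations then have the same $S_0$, and $B_1=B_2$ on $\Sw$. In particular
\begin{equation}\label{eq:Wid}
U_1(t)=U_2(t)\qquad\text{for }|t|\ge T-1 .
\end{equation}
Fix $t_0\in(-T,T)$. The operator $W$ in \eqref{eq:W} is an automorphism of $\Sw$ and of every $H^k$.

The objects of Section~\ref{sec:geo} now carry an index $j=1,2$. A line $\lambda\in\Lambda$ determines two bicharacteristics $c_j=(x_j,\xi_j)$. We put
$$
\kappa=\omega_2\circ\omega_1^{-1}:\In_1\to\In_2,\qquad\text{so that }\kappa(c_1(0))=c_2(0).
$$
Let $\Lambda_0$ be the set of lines for which both $c_1$ and $c_2$ are escaping, and let $\Omega_j\subset\RR^n$ be the projection of $\omega_j(\Lambda_0)$. By Lemma~\ref{lem:geo}, $\Lambda_0$ is open and dense in $\Lambda$, and $\Omega_j$ is open and dense in $\RR^n$. Since $\Lambda_0$ is invariant under the flow, $x_j(\RR)\subset\Omega_j$ for $\lambda\in\Lambda_0$.

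\subsection{An identity along geodesics}\label{sec:ray}

\begin{proposition}\label{prop:ray}
For every $\lambda\in\Lambda_0$ and $v\in\Sw$,
\begin{equation}\label{eq:ray}
\int_\RR\beta_1(t_0,x_1(\tau))\,|v(x_1(\tau))|^{p-1}\,d\tau=\int_\RR\beta_2(t_0,x_2(\tau))\,|Wv(x_2(\tau))|^{p-1}\,d\tau .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Wid}, the integrands defining $B_1$ and $B_2$ agree for $|t|\ge T$. So the integrals over $[-T,T]$ are equal.

Put $f=U_1(t_0)^{-1}v$, and let $f_h$ be an $L^2$-normalized packet on $\lambda$. Evaluated at $f+\mu f_h$ with $\mu\in\CC$, the two integrals are polynomials in $\mu$ and $\overline\mu$. Comparing the coefficients of $\mu$, we see that
$$
\int_{-T}^TU_j(t)^{-1}\big(q_j\,U_j(t)f_h\big)\,dt,\qquad q_j=\beta_j|U_j(t)f|^{p-1},
$$
does not depend on $j$. Pair with $f_h$ in $L^2(dz)$ and use \eqref{eq:pairing}. It follows that
$$
\int_{-T}^T\!\int q_j\,U_j(t)f_h\ \overline{U_j^\dagger(t)f_h}\,dg_j(t)\,dt
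$$
does not depend on $j$. Now divide by $h$ and apply Proposition~\ref{prop:limit}. Since $U_1(t_0)f=v$ and $U_2(t_0)f=Wv$, the result is \eqref{eq:ray}.
\end{proof}

\begin{cor}\label{cor:vanish}
Let $\lambda\in\Lambda_0$. If $v\in\Sw$ vanishes on $x_1(\RR)$, then $Wv$ vanishes on $x_2(\RR)$.
\end{cor}

\begin{proof}
Apply \eqref{eq:ray} to $w+\mu v$ with $w\in\Sw$. The left side does not depend on $\mu$. The coefficient of $\mu$ on the right therefore vanishes:
$$
\int_\RR\Big(\beta_2\,|Ww|^{p-3}\,\overline{Ww}\ Wv\Big)(x_2(\tau))\,d\tau=0 .
$$
Choose $w=W^{-1}(\beta_2(t_0,\cdot)Wv)$. The integrand becomes $|\beta_2Wv|^{p-1}$, and $\beta_2$ has no zeros.
\end{proof}

\subsection{Locality of the comparison operator}\label{sec:local}

\begin{proposition}\label{prop:local}
There are a bijection $\psi$ of $\RR^n$ and a function $m$ without zeros such that
$$
Wv(y)=m(y)\,v(\psi(y))\qquad\text{for all }v\in\Sw,\ y\in\RR^n .
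$$
Moreover, $\psi(y)=y$ for $|y|>R$.
\end{proposition}

\begin{proof}
Define tempered distributions $\ell_y$ and $\ell'_x$ by
$$
\ell_y(v)=Wv(y),\qquad\ell'_x(v)=W^{-1}v(x).
$$
They are nonzero because $W$ and $W^{-1}$ are onto. They belong to $H^{-k_0}$, where $k_0=\lfloor n/2\rfloor+1$. As $k_0\le n/2+1$, an element of $H^{-k_0}$ supported at one point is a multiple of the Dirac mass there. Thus, near an isolated point of its support, $\ell_y$ is a nonzero multiple of a Dirac mass. Every statement below about $\ell_y$ has a counterpart for $\ell'_x$, obtained by exchanging the two equations.

\smallskip
\emph{Step 1. If $y\in\Omega_2$, then $\supp\ell_y$ is a discrete subset of $\Omega_1$.}

Let $\Lambda_y$ be the set of $\lambda\in\Lambda_0$ with $x_2(0)=y$. It is homeomorphic to a nonempty open subset of $S^{n-1}$, so it is infinite. For $\lambda\in\Lambda_y$ the set $x_1(\RR)$ is closed, and Corollary~\ref{cor:vanish} gives
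\begin{equation}\label{eq:supp}
\supp\ell_y\subset x_1(\RR)\subset\Omega_1 .
\end{equation}

Fix $\lambda\in\Lambda_y$. For another line $\lambda'\in\Lambda_y$, let $x_1'$ be the corresponding geodesic of $g_1(t_0)$. If $x_1'(\tau)=x_1(\pm\tau+\tau')$ for some $\tau'$, then $\lambda'$ lies on one of two fixed orbits of the free flow on $\Lambda$. Each orbit meets $\Lambda_y$ in a finite set, because an escaping geodesic passes through $y$ only finitely often. We can therefore choose $\lambda'$ so that $x_1'$ is not a reparametrization of $x_1$.

Both curves are proper. If $x_1(\RR)\cap x_1'(\RR)$ had an accumulation point, the two geodesics would be tangent there, and one would be a reparametrization of the other. So the intersection is discrete. It contains $\supp\ell_y$ by \eqref{eq:supp}.

\smallskip
\emph{Step 2. For any $y$, if $x$ is an isolated point of $\supp\ell_y$, then}
\begin{equation}\label{eq:fibre}
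\kappa(\In_1(x))\subset\In_2(y).
\end{equation}

Let $c_1$ be an incoming bicharacteristic with $x_1(0)=x$, and let $c_2$ come in along the same line. Take $\varphi\in C_c^\infty$ with $\varphi(0)=1$, and put $v_h=\TT_{c_1}(0)\varphi$. The support of $v_h$ shrinks to $x$ as $h\to0$. Hence, for small $h$,
\begin{equation}\label{eq:big}
|Wv_h(y)|=|\ell_y(v_h)|=Ch^{-n/4}\qquad\text{with }C>0 .
\end{equation}
Apply Proposition~\ref{prop:packet}(b) for $P_1$, and then part (a) for $P_2$, with $k=k_0$ and $N=1$. This gives a packet $f_h$ and a regular family $\varphi_h$ such that, in $H^{k_0}\subset L^\infty$,
$$
Wv_h=U_2(t_0)f_h+O(h)=\TT_{c_2}(0)\varphi_h(0)+O(h).
$$
The functions $\varphi_h(0)$ are bounded in $\Sw$. If $x_2(0)\ne y$, the right side is $O(h)$ at $y$, which contradicts \eqref{eq:big}. So $x_2(0)=y$, as claimed.

\smallskip
\emph{Step 3. If $y\in\Omega_2$, then $\supp\ell_y$ is a single point.}

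Let $x\in\supp\ell_y$. By Step 1, $x$ is isolated in this support and $x\in\Omega_1$. The counterpart of Step 1 shows that $\supp\ell'_x$ is discrete. Choose a point $y'$ in it. Step 2 and its counterpart give
$$
\In_2(y')\subset\kappa(\In_1(x))\subset\In_2(y).
$$
The first set is nonempty by Lemma~\ref{lem:geo}. Hence $y'=y$ and $\In_1(x)=\kappa^{-1}(\In_2(y))$. This identity determines $x$ from $y$.

\smallskip
\emph{Step 4. Conclusion.}

Let $v,w\in C_c^\infty$ have disjoint supports. By Step 3, $Wv\cdot Ww=0$ on $\Omega_2$, and hence everywhere by continuity. If some $\ell_y$ had two points in its support, we could choose such $v,w$ with $\ell_y(v)\ell_y(w)\ne0$. So for \emph{every} $y$ the support is a single point $\psi(y)$, and $\ell_y=m(y)\delta_{\psi(y)}$ with $m(y)\ne0$. The operator $W^{-1}$ has a representation of the same kind. Composing the two in either order shows that $\psi$ is bijective.

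Finally, let $|x|>R$ and $\xi=-x/|x|$. The backward ray from $(x,\xi)$ does not meet $\{|z|\le R\}$, so $\kappa(x,\xi)=(x,\xi)$. Step 2 with $y=\psi^{-1}(x)$ now gives $y=x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Assume (i). If $u$ solves the first equation, then $Gu$ solves the second, and $Gu=u$ for large $|t|$. The uniqueness in Proposition~\ref{prop:forward} gives (ii). Clearly (ii) implies (iii).

Assume (iii). By Proposition~\ref{prop:local} and \eqref{eq:Wid}, for every $t$ we have
$$
W(t)v=m(t,\cdot)\,(v\circ\psi_t).
$$
Here $W(t)=\mathrm{Id}$ for $|t|\ge T-1$, and $\psi_t(y)=y$ for $|y|>R$.

\emph{Smoothness.} For $v\in\Sw$, the function $W(t)v(y)$ is smooth in $(t,y)$ by Lemma~\ref{lem:prop}. Given a point of spacetime, choose $v$ so that this function is nonzero there. Near that point,
$$
(\psi_t)_l=\frac{W(t)(z_lv)}{W(t)v},\qquad m=\frac{W(t)v}{v\circ\psi_t}.
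$$
So $m$ and $\Psi(t,y)=(t,\psi_t(y))$ are smooth. The same argument for $W(t)^{-1}$ shows that $\Psi$ is a diffeomorphism.

\emph{The linear part.} Let $Gu=m\cdot(u\circ\Psi)$. Since $P_j=U_j(t)D_tU_j(t)^{-1}$, we have $P_2G=GP_1$. Equivalently,
\begin{equation}\label{eq:conj}
m^{-1}P_2\,m=D_t+X\cdot D_z+\Delta_{\psi_t^*g_1,\,\psi_t^*A_1}+V_1\circ\Psi ,
\end{equation}
where $X$ is a real vector field that vanishes for $|z|>R$. Comparing the second order terms gives $g_2(t)=\psi_t^*g_1(t)$.

On $\{|z|>R\}$, equation \eqref{eq:conj} says that $m$ commutes with $D_t+\Delta$. The first order terms give $d_zm=0$ there, and the zeroth order terms then give $\partial_tm=0$. Since $m=1$ for $t\le-T$, we conclude that $m=1$ for $|z|>R$.

On all of spacetime, comparing the first order terms in \eqref{eq:conj} shows that $m^{-1}D_zm$ is real, because $X$, $A_1$ and $A_2$ are real. Thus $d_z|m|=0$, and so $|m|=1$. Hence $G$ is a gauge transformation.

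\emph{The nonlinear part.} Fix $t_0\in(-T,T)$ and $\lambda\in\Lambda_0$. The map $\psi_{t_0}$ is an isometry that equals the identity for $|z|>R$. Hence $\psi_{t_0}\circ x_2=x_1$. Put $b=(\beta_1\circ\Psi-\beta_2)(t_0,\cdot)$. Then \eqref{eq:ray} becomes
\begin{equation}\label{eq:b}
\int_\RR b(x_2(\tau))\,|v(x_2(\tau))|^{p-1}\,d\tau=0\qquad\text{for all }v\in C_c^\infty .
\end{equation}
Let $\nu$ be the push-forward of $d\tau$ by $x_2$. It is a positive Radon measure with support $x_2(\RR)$. Every nonnegative function in $C_c(\RR^n)$ is a uniform limit of functions $|v|^{p-1}$ with supports in a fixed compact set. So \eqref{eq:b} gives $b\,\nu=0$, and therefore $b=0$ on $x_2(\RR)$. These curves cover the dense set $\Omega_2$. Hence $\beta_2=\beta_1\circ\Psi$, which proves (i). \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An isometry of a connected manifold that is the identity on an open set is the identity. Hence $\Psi=\mathrm{Id}$ and $\beta_1=\beta_2$. Since $\RR^{n+1}$ is simply connected and the complement of a ball is connected, we can write $m=e^{i\theta}$ with $\theta\in C_c^\infty$ real. The two formulas then follow from \eqref{eq:conj}.
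\end{proof}

\subsection{Polynomial nonlinearities}
Only the lowest order coefficient needs to be free of zeros.

\begin{theorem}\label{thm:poly}
Let $P_1,P_2$ be admissible, and consider the equations
$$
P_ju=\sum_r\beta_{j,r}|u|^{r-1}u,\qquad j=1,2,
$$
where the sum is finite and runs over odd $r\ge p$. Assume that each $\beta_{j,r}$ is smooth and, outside a compact set, equals a constant independent of $j$. Assume also that $\beta_{1,p}$ and $\beta_{2,p}$ have no zeros. If the scattering maps agree near $0$, then there is a gauge transformation with $P_2G=GP_1$ and $\beta_{2,r}=\beta_{1,r}\circ\Psi$ for all $r$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:alg} applies to each term. So the scattering maps exist, and \eqref{eq:born} holds with $\beta=\beta_{j,p}$ and remainder $O(\epsilon^{p+2})$. The proof of Theorem~\ref{thm:main} therefore gives $G$. After transforming the first equation by $G$, we may assume that $P_1=P_2$.

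Suppose that $r$ is the least index for which $b=\beta_{1,r}-\beta_{2,r}$ is not identically zero. Subtract the two versions of \eqref{eq:inteq} with data $\epsilon f$. This gives first $a_1-a_2=O(\epsilon^r)$, and then
$$
S_1(\epsilon f)-S_2(\epsilon f)=i\epsilon^rS_0\int_{-T}^TU(t)^{-1}\big(b|U(t)f|^{r-1}U(t)f\big)\,dt+O(\epsilon^{r+2}).
$$
So the integral vanishes for all $f\in\Sw$. The proof of Proposition~\ref{prop:ray} now yields \eqref{eq:b} with $r$ in place of $p$, at every time and along every escaping geodesic. As in Section~\ref{sec:proof}, this forces $b=0$, a contradiction.
\end{proof}

\appendix
\section{Propagation of wave packets along a bicharacteristic}\label{app}

We prove Proposition~\ref{prop:packet}. Write $\TT=\TT_c(\tau)$. Choose $\tau_*\ge1$ so that $c=\lambda$ for $\tau\le-\tau_*$, and
\begin{equation}\label{eq:far}
|x(\tau)|\ge R+|\tau|\qquad\text{for }\tau\in I,\ |\tau|\ge\tau_* .
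\end{equation}
This is possible because the speed is $2$. We take $h$ so small that $t_0-h\tau_*>-T$.

\subsection*{The conjugated operator}
Using $\xi\cdot\dot x=2$, we compute
\begin{gather*}
\TT^{-1}z\,\TT=x+h^{1/2}Z,\qquad\TT^{-1}hD_z\,\TT=\xi+h^{1/2}D_Z,\\
\TT^{-1}D_\tau\TT=D_\tau-h^{-1}+h^{-1/2}(\dot\xi\cdot Z-\dot x\cdot D_Z).
\end{gather*}
In particular, wherever $c$ is a Euclidean line,
\begin{equation}\label{eq:freeconj}
h\,\TT^{-1}(D_t+\Delta)\TT=D_\tau+\Delta_Z .
\end{equation}
In general
$$
hP=D_\tau+h^{-1}g^{jk}(hD_{z_j})(hD_{z_k})+b^j\,hD_{z_j}+hd ,
$$
with smooth coefficients all of whose derivatives are bounded. After conjugation, the coefficients are evaluated at $(t_0+h\tau,\,x+h^{1/2}Z)$, and we expand them in powers of $h^{1/2}$. The terms of order $h^{-1}$ cancel because $\sigma(x,\xi)=1$. Those of order $h^{-1/2}$ cancel by Hamilton's equations. For each $M$ we obtain
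\begin{equation}\label{eq:expand}
h\,\TT^{-1}P\,\TT=D_\tau+\sum_{l=0}^Mh^{l/2}Q_l(\tau)+h^{(M+1)/2}E_{M,h}(\tau),
\end{equation}
with the following properties.
\begin{itemize}
\item Each $Q_l$ is a differential operator in $Z$ with polynomial coefficients, smooth in $\tau$ and independent of $h$.
\item $Q_0$ is the Weyl quantization of a real quadratic form, plus a complex scalar function of $\tau$.
\item For $|\tau|\le\tau_*$, $E_{M,h}$ is a differential operator of order at most two. Its coefficients and their $Z$-derivatives are polynomially bounded, uniformly in $h$.
\item For $\tau\in I$ with $|\tau|\ge\tau_*$, we have $Q_0=\Delta_Z$ and $Q_l=0$ for $l\ge1$, by \eqref{eq:far}.
\end{itemize}

\subsection*{Regular approximate solutions}
The commutator of $Q_0$ with a generator $Z_j$ or $D_{Z_j}$ is a linear combination of generators. Its propagator, which is a scalar multiple of a metaplectic operator, is therefore bounded on every $\Sigma^k$, locally uniformly in $\tau$.

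Let $\tau_0\in\{-\tau_*,0\}$, and let the initial value $\varphi$ range over a bounded subset of $\Sw$. Solve successively, for $0\le l\le M$,
$$
(D_\tau+Q_0)\varphi^{(l)}=-\sum_{i=1}^lQ_i\varphi^{(l-i)},\qquad\varphi^{(0)}(\tau_0)=\varphi,\quad\varphi^{(l)}(\tau_0)=0\ \ (l\ge1),
$$
and put $\varphi_h=\sum_{l\le M}h^{l/2}\varphi^{(l)}$. This family is bounded in $\Sw$ for $\tau\in I$ with $|\tau|\le\tau_*$. For $|\tau|\ge\tau_*$ it solves $(D_\tau+\Delta_Z)\varphi_h=0$. The generators $D_Z$ and $Z-2\tau D_Z$ commute with this equation, so \eqref{eq:regular} holds on all of $I$.

Let $u_h=\TT\varphi_h$, and note that $\|\TT w\|_{H^k}\lesssim h^{-k}\|w\|_{H^k}$. For $|\tau|\le\tau_*$, \eqref{eq:expand} gives
$$
\|Pu_h\|_{H^k}\lesssim h^{(M+1)/2-k-1}.
$$
For $|\tau|\ge\tau_*$, \eqref{eq:freeconj} gives $Pu_h=(P-D_t-\Delta)u_h$. This function is supported in $\{|z|\le R\}$, where $|Z|\ge|\tau|h^{-1/2}$ by \eqref{eq:far}. Using \eqref{eq:regular} with $|\alpha|=L$, we get
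$$
\|Pu_h\|_{H^k}\lesssim h^{L/2-k-2}\qquad\text{for every }L .
$$
Choosing $M$ and $L$ large, we have $\|Pu_h\|_{H^k}\lesssim h^N$ uniformly for $\tau\in I$.

\subsection*{Conclusion}
For $\tau\le-\tau_*$ we have $\TT=\TT_\lambda(\tau)$ and $\varphi_h(\tau)=e^{-i\tau\Delta}\chi_h$, with $\chi_h$ bounded in $\Sw$. So in this range $u_h=e^{-it\Delta}f_h$ for a packet $f_h$ on $\lambda$. In particular $u_h=U(t)f_h$ at $t=-T$. Duhamel's formula and Lemma~\ref{lem:prop} give
$$
\|U(t)f_h-u_h(t)\|_{H^k}\lesssim h^N\qquad\text{for }\tau\in I,\ |t|\le T .
$$
For (a), take $\tau_0=-\tau_*$ and $\varphi=e^{i\tau_*\Delta}\chi_h$, with $\chi_h$ from \eqref{eq:packet}. The packet produced by the construction is then the given one. For (b), take $\tau_0=0$ and the given $\varphi$, so that $u_h(t_0)=\TT_c(0)\varphi$. \qed

\end{document}
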